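\documentclass[12pt]{article}
\usepackage{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\CP}{\mathbf{CP}}
\newcommand{\la}{\lambda}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Bohr--Sommerfeld Liouville domains as sublevel sets\\ in complements of hyperplane sections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a Bohr--Sommerfeld Liouville domain $W$ in a closed symplectic manifold $X$ is disjoint from symplectic hyperplane sections $Y$ of all large degrees such that $X\setminus Y$ is obtained from $W$ by attaching Weinstein handles. The domain is neither shrunk nor assumed to be Weinstein. This extends Vérine's theorem on Lagrangian submanifolds and answers two questions of Mark and Tosun. It follows that the Lefschetz hyperplane theorem fails for symplectic hyperplane sections in every closed integral symplectic manifold of dimension at least six. For instance, $\CP^3$ contains symplectic hypersurfaces with any given first Betti number. In the Kähler case, we find the optimal order of the degree in Vérine's theorem and remove the Bohr--Sommerfeld hypothesis.
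\end{abstract}

Closed Lagrangian submanifolds are rationally convex. This was shown by Duval--Sibony \cite{DS95} in $\C^n$ and by Guedj \cite{Gue99} in projective manifolds. Auroux--Gayet--Mohsen \cite{AGM01} obtained a symplectic counterpart using the hypersurfaces of Donaldson \cite{Don96}. Vérine \cite{Ver18} refined these results in both categories: a Bohr--Sommerfeld Lagrangian $Q$ is the Morse--Bott minimum of a convex exhausting function on the complement of a hyperplane section of any large degree. In particular, a thin tube around $Q$ is a sublevel set of that function. We ask which domains can replace this tube in the symplectic category, and how large the degree must be in the Kähler category. Both answers involve the following condition.

\begin{defi}
Let $(X,\omega)$ be a closed symplectic manifold, $A\subset X$ a compact submanifold, possibly with boundary, and $\la$ a primitive of $\omega|_A$. Write $[\omega,\la]\in H^2(X,A;\R)$ for the class $\Sigma\mapsto\int_\Sigma\omega-\int_{\partial\Sigma}\la$. The pair $(A,\la)$ is \emph{Bohr--Sommerfeld at level $k$} if $k[\omega,\la]$ takes integer values on $H_2(X,A;\Z)$. For an isotropic submanifold we take $\la=0$ unless otherwise stated.
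\end{defi}

Level $1$, which is Vérine's condition, implies every level. We write $\dim X=2n$, call $X$ \emph{integral} if $\omega$ has integer periods, and use the following terms.
\begin{itemize}
\item A \emph{hyperplane section of degree $k$} is a closed symplectic (or complex) submanifold of real codimension $2$ which is Poincaré dual to $k[\omega]$.
\item A \emph{Liouville domain} in $X$ is a compact codimension $0$ submanifold $W$ with a primitive $\la$ of $\omega|_W$ whose Liouville field $Z$, given by $\iota_Z\omega=\la$, points outwards along $\partial W$.
\item A field $Z$ is a \emph{pseudogradient} of $f$ if $Z\cdot f\ge c(|Z|^2+|df|^2)$ on each compact set, for some $c>0$. A function is \emph{$\omega$-convex} if it has a Liouville pseudogradient, and \emph{$\C$-convex} if it is strictly plurisubharmonic.
\end{itemize}
Here is the main theorem.

\begin{theo}\label{main}
Let $(W,\la)$ be a Liouville domain in a closed symplectic manifold $(X,\omega)$, and let $f_W:W\to(-\infty,0]$ be any function with regular zero level $\partial W$. There is an integer $k_0$ such that, whenever $k\ge k_0$ and $(W,\la)$ is Bohr--Sommerfeld at level $k$, there exist:
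\begin{itemize}
\item a symplectic hyperplane section $Y$ of degree $k$ disjoint from $W$;
\item a primitive $\la_Y$ of $\omega$ on $X\setminus Y$ extending $\la$;
\item an exhausting function $f:X\setminus Y\to\R$ extending $f_W$, with $W=\{f\le0\}$, whose restriction to $\{f\ge0\}$ is Morse, has finitely many critical points and admits the Liouville field of $\la_Y$ as a pseudogradient.
\end{itemize}
The integer $k_0$ can be chosen uniformly when $\la$ varies in a compact smooth family.
\end{theo}

If $Z$ is a pseudogradient of $f_W$, then $f$ is $\omega$-convex. So every Bohr--Sommerfeld Weinstein structure extends, unchanged, to the complement of a hyperplane section. Taking for $W$ a cotangent tube around a Lagrangian gives \cite[Theorem 3]{Ver18}, now with a tube prescribed in advance. Taking $W=\emptyset$ gives the theorem of Donaldson and Giroux \cite{Gir18}. The hypotheses cannot be weakened: the conclusion forces $W$ to be a Liouville domain, and also the Bohr--Sommerfeld condition when $Y$ is connected (Lemma \ref{necessary}).

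The closest earlier result for domains is due to Mark and Tosun \cite[Theorem 1.12]{MT25}. For a Weinstein domain $W$, they find hyperplane sections through a given outside point which avoid a contraction of $W$ by the Liouville flow. They leave open whether the contraction is needed, and whether Liouville domains can be allowed. The next statement settles both points.

\begin{coro}\label{convex}
Let $(W,\la)$ be any Liouville domain in a closed integral symplectic manifold $X$, and let $x\in X\setminus W$. For all large $k$, the following are equivalent:
\begin{enumerate}[(i)]
\item $k[\omega]$ has an integral lift vanishing on $W$;
\item some symplectic hyperplane section of degree $k$ contains $x$ and avoids $W$.
\end{enumerate}
Condition (i) holds for all multiples of some integer. When it holds, so does the conclusion of Theorem \ref{main}, after adding to $\la$ a closed form of size $O(1/k)$.
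\end{coro}

Complex hyperplane sections and Donaldson's have Weinstein complements, so they satisfy the Lefschetz hyperplane theorem. The only other behaviour we know of in the literature is Auroux's disconnected sections in the $4$-torus, described in \cite{Gir18}. Applying Theorem \ref{main} to domains which are not Weinstein, we obtain:

\begin{theo}\label{exotic}
Let $X$ be a closed connected integral symplectic manifold of dimension $2n\ge6$, and let $r\ge0$ be an integer. For all large $k$, there is a connected symplectic hyperplane section $Y$ of degree $k$ with $H_{n+1}(X\setminus Y;\Z)\cong\Z^r$. If $X=\CP^n$, then $b_{n-2}(Y)=b_{n-2}(\CP^n)+r$.
\end{theo}

For $r>0$ the complement is not Weinstein, and in $\CP^n$ the manifold $Y$ is not homotopy equivalent to any smooth complex hypersurface. The symplectic isotopy problem therefore has a negative answer in $\CP^n$ for every $n\ge3$. In $\CP^3$ we get $b_1(Y)=r$, so $Y$ admits no Kähler structure when $r$ is odd. This contrasts with Hind's uniqueness theorem in low degree \cite{Hin06}.

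In the Kähler category we improve \cite[Theorem 2]{Ver18} as follows. The \emph{reach} of a submanifold is its normal injectivity radius.

\begin{theo}\label{kahler}
Let $(X,\omega)$ be a closed Kähler manifold. Call $k$ a \emph{good degree} for a closed isotropic submanifold $Q$ if there are a complex hyperplane section $Y$ of degree $k$ disjoint from $Q$ and a $\C$-convex exhausting function on $X\setminus Y$ whose minimum is Morse--Bott and attained exactly on $Q$, with finitely many other critical points, all nondegenerate.
\begin{enumerate}[(a)]
\item There is $C=C(X,\omega)$ such that $k$ is good whenever $Q$ has reach at least $\varrho\in(0,1]$, $k\ge C\varrho^{-2}$ and $Q$ is Bohr--Sommerfeld at level $k$.
\item For $n\ge2$, the flat torus $(\C/\Z[i])^n$ contains Lagrangian tori $Q_m$ $(m\ge2)$, Bohr--Sommerfeld at level $1$ and all equivalent under symplectomorphisms, such that $Q_m$ has reach at least $c/m$ and no good degree below $cm^2$. Here $c=c(n)>0$.
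\item For an arbitrary $Q$, a sufficiently large $k$ is good if and only if $k[\omega]$ has an integral lift vanishing on $Q$.
\end{enumerate}
\end{theo}

We make no claim about the isotopy problem in $\CP^2$, nor about the question of Eliashberg--Ganatra--Lazarev \cite{EGL15} on the regularity of exact Lagrangians in a given Weinstein manifold.

Section \ref{pairs} collects three lemmas on the Bohr--Sommerfeld condition. Section \ref{sympl} proves Theorem \ref{main} and Corollary \ref{convex}. There we use the Lovász local lemma in place of Donaldson's transversality theorem. Theorems \ref{exotic} and \ref{kahler} are proved in Sections \ref{exo} and \ref{kah}.

\section{Bohr--Sommerfeld pairs...}\label{pairs}

The lemmas of this section are the versions for pairs of \cite[Lemmas 4--6]{Ver18}. The first explains the hypothesis of Theorem \ref{main}.

\begin{lem}\label{necessary}
Suppose that $\la$ extends to a primitive of $\omega$ on $X\setminus Y$, where $Y$ is a connected hyperplane section of degree $k$ disjoint from $A$. Then $(A,\la)$ is Bohr--Sommerfeld at level $k$.
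\end{lem}

\begin{proof}
The line $H^2(X,X\setminus Y;\R)$ contains $k[\omega,\la]$ and the Thom class of $Y$. Both map to the nonzero class $k[\omega]$, so they are equal. The Thom class is integral, and so is its restriction to $(X,A)$.
\end{proof}

\begin{lem}[Adjusting the primitive]\label{adjust}
Given $(A,\la)$, there is a cube $\mathcal B$ in a finite-dimensional space of closed $1$-forms on $A$ with the following property. If $k[\omega]$ has an integral lift vanishing on $A$, then $(A,\la+\beta/k)$ is Bohr--Sommerfeld at level $k$ for some $\beta\in\mathcal B$.
\end{lem}

\begin{proof}
Let $\beta_1,\dots,\beta_b$ be closed forms representing a basis of $H^1(A;\Z)$. The lift comes from a class in $H^2(X,A;\Z)$. By the exact sequence of the pair, the real image of this class is $k[\omega,\la+\beta/k]$ for some $\beta=\sum t_j\beta_j$. Changing the $t_j$ by integers preserves integrality, so we may take $t_j\in[0,1]$.
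\end{proof}

A \emph{bundle of level $k$} will mean a Hermitian line bundle with a unitary connection $\nabla$ of curvature $-2\pi ik\omega$. On a Kähler manifold, the antilinear part $\nabla''$ makes it a holomorphic bundle.

\begin{lem}[Line bundles]\label{bundle}
Extend $\la$ to a primitive of $\omega$ near $A$. If $(A,\la)$ is Bohr--Sommerfeld at level $k$, there are a bundle $E\to X$ of level $k$ and a unit section $\sigma$ of $E$ near $A$ such that
\begin{equation}\label{sigma}
\nabla\sigma=-2\pi ik\la\,\sigma .
\end{equation}
\end{lem}

\begin{proof}
Let $U$ be a compact regular neighbourhood of $A$. By the universal coefficient theorem, $k[\omega,\la]$ lifts to $H^2(X,U;\Z)$. The lift is the relative Chern class of a Hermitian line bundle $E$ with a unit section $\sigma$ over $U$. Choose a unitary connection $\nabla_0$ satisfying \eqref{sigma} on $U$, with curvature $-2\pi i\omega_0$. Then $(\omega_0,k\la)$ represents the relative Chern class. Hence $k\omega-\omega_0=d\gamma$ for a form $\gamma$ vanishing near $A$, and we take $\nabla=\nabla_0-2\pi i\gamma$.
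\end{proof}

\section{...As sublevel sets in symplectic complements}\label{sympl}

Only the outside of $W$ matters. We therefore work on a \emph{cap}: a compact symplectic manifold $(P,\omega)$ with a primitive $\la$ near its possibly empty boundary $M$, whose Liouville field $Z$ points inwards along $M$.

Let $J$ be a compatible almost complex structure and $E$ a bundle of level $k$. We set $d^cu=-du\circ J$, measure with $g=k\omega(\cdot,J\cdot)$, and split $\nabla=\nabla'+\nabla''$ into its linear and antilinear parts. Following Giroux \cite{Gir18}, we call a section $s$ \emph{quasiholomorphic} if $|\nabla''s|\le\frac12|\nabla's|$ everywhere.

For a complex covector $\gamma=\gamma_1+i\gamma_2$, the norms of $\gamma'$ and $\gamma''$ are proportional to $|\gamma_2-\gamma_1\circ J|$ and $|\gamma_2+\gamma_1\circ J|$. So $|\gamma''|\le\frac12|\gamma'|$ implies
\begin{equation}\label{lin}
\gamma_1(v)\ge\tfrac3{10}\bigl(|\gamma_1|^2+|\gamma_2|^2\bigr),\qquad\text{where }\iota_v(k\omega)=\gamma_2
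\end{equation}
(this is the computation of \cite[Lemma 12]{Gir18}). If moreover $\gamma\neq0$, then $\gamma$ is onto $\C$ and its kernel is symplectic and positively cooriented.

\begin{prop}\label{cap}
For every cap there is $k_0$ with the following property. Let $k\ge k_0$, and let $E\to P$ be a bundle of level $k$ with a unit section $\sigma$ satisfying \eqref{sigma} near $M$. Then there are a compatible $J$ and a section $s$ of $E$ such that:
\begin{enumerate}[(a)]
\item $s$ is quasiholomorphic and vanishes transversally, and $-\log|s|$ is Morse;
\item near $M$, $s=e^{-u}\sigma$ with $u$ real and $Z\cdot u>0$;
\item $|s|$ is constant on $M$ and smaller elsewhere, if $M\ne\emptyset$.
\end{enumerate}
The integer $k_0$ is uniform when $\la$ varies in a compact smooth family.
\end{prop}

No fillability of $M$ is assumed. Since the proof of Lemma \ref{bundle} also applies to $(P,M)$, every cap with rational class $[\omega,\la]$ is a Donaldson cap in the terminology of \cite{LM16}. We first draw the consequences of the proposition.

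\begin{proof}[Proof of Theorem \ref{main}]
Take $E$ and $\sigma$ from Lemma \ref{bundle}, and apply the proposition to $P=X\setminus\operatorname{Int}W$. By (b), $s$ extends over $W$ without zeros. By (a) and \eqref{lin}, $Y=s^{-1}(0)$ is a symplectic hyperplane section of degree $k$.

On $P\setminus Y$, put $f_1=-\log|s|$ and define a real form $\la_Y$ by
\[ \nabla s=-(df_1+2\pi ik\la_Y)\,s. \]
It is a primitive of $\omega$, equal to $\la$ near $M$. By \eqref{lin}, its Liouville field is a pseudogradient of $f_1$. The function $f_1$ is exhausting and Morse. It has no critical point near $Y$, where $\nabla s$ is onto, so it has only finitely many.

Extend $f_W$ to a thin collar of $M$ in $P$ on which $Z\cdot f_W>0$ and $Z\cdot f_1>0$. Choose a constant $c$ with $f_1+c>f_W$ on this collar. By (c), $f_1+c>0$ on all of $P\setminus Y$. Let $\beta$ be a cutoff function, nondecreasing along $Z$, equal to $0$ near $W$ and to $1$ beyond the collar. Then $f=(1-\beta)f_W+\beta(f_1+c)$ satisfies $Z\cdot f>0$ on the collar and has all the required properties.
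\end{proof}

\begin{proof}[Proof of Corollary \ref{convex}]
If (ii) holds, the Poincaré dual of the section is the lift required in (i). Any integral lift of $[\omega]$ restricts to a torsion class on $W$, so (i) holds for all multiples of some integer.

Assume (i). The forms $\la+\epsilon\beta$, with $\beta\in\mathcal B$ and $0\le\epsilon\le\epsilon_0$, make up a compact family of Liouville forms if $\epsilon_0$ is small. By Lemma \ref{adjust}, Theorem \ref{main} applies to some $\la+\beta/k$ once $k$ is large. The resulting $Y$ meets every component $P_0$ of $X\setminus\operatorname{Int}W$. Otherwise Stokes' formula for $\la_Y\wedge\omega^{n-1}$ would give $\int_{P_0}\omega^n\le0$. So a Hamiltonian diffeomorphism supported in $X\setminus W$ takes a point of $Y$ to $x$.
\end{proof}

We now prove Proposition \ref{cap}. As in \cite{AGM01,MT25}, we add a large section to keep the zeros away from a given set. Comparing with $\sigma$ along a contact hypersurface is also the idea behind the open books of Giroux--Mohsen \cite{Gir02}. The difficulty is that this large section varies much faster than Donaldson's sections. We slow it down by stretching $J$ in the Reeb direction.

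There are two parameters: a large number $R$, and then $k$, which is large in terms of $R$. The constants $C,c>0$ depend on neither.

The Liouville flow identifies a collar of $M$ with $[1,p_7]\times M$, where $p_j=1+ja$ for some $a>0$. There $\la=p\alpha$, with $\alpha$ a contact form. Parallel transport in the $p$ direction extends $\sigma$ to the collar and preserves \eqref{sigma}. Let $T$ be the Reeb field and $J_\xi$ a $d\alpha$-compatible complex structure on $\xi=\ker\alpha$. Fix $\chi:[1,p_7]\to[0,1]$, equal to $1$ for $p\le p_4$ and to $0$ for $p\ge p_5$. On the collar, set
\begin{equation}\label{J}
h=k^{-1/2}+R^{-4}\chi(p),\qquad J|_\xi=J_\xi,\qquad J\partial_p=\frac{1}{kh^2}\,T .
\end{equation}
For $p\ge p_5$ this compatible structure does not depend on $R$ or $k$, and we extend it to $P$ once and for all. We assume $k\ge R^8$, so that $h\le2R^{-4}$. Put
\[ \Phi=\int_{p_2}^p \frac{q\,dq}{h(q)^2},\qquad \tau_0=e^{-2\pi\Phi}\sigma . \]
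We have $d^cp=kh^2\alpha$, hence $d^c\Phi=k\la$ and
\[ \nabla\tau_0=-2\pi(d\Phi+i\,d^c\Phi)\,\tau_0 . \]
Thus $\tau_0$ is $J$-holomorphic, whatever the choice of $J_\xi$. Let $P'=P\setminus\{p<p_1\}$.

\begin{lem}[Kähler charts]\label{charts}
Each $x\in P'$ is the centre of a chart $\zeta_x:U_x\to\{|\zeta|<4R\}\subset\C^n$, disjoint from $\{p\le1+a/2\}$, whose complex structure $J_x$ satisfies the following, with norms taken in the chart:
\begin{enumerate}[(i)]
\item $k\omega=dd^c\varphi_x$ for $J_x$, where $\|\varphi_x-\frac14|\zeta_x|^2\|_{\cC^4}\le C/R$;
\item $\|J-J_x\|_{\cC^2}\le CRk^{-1/2}$;
\item if $U_x$ meets $\{p\le p_4\}$, then $\tau_0$ is $J_x$-holomorphic and $\|d\Phi\|_{\cC^1}\le CR^4$.
\end{enumerate}
\end{lem}

\begin{proof}
If $x\notin\{p\le p_6\}$, take a Darboux chart in which $J$ is standard at $x$, and dilate it by $\sqrt k$. For large $k$, this chart avoids $\{p\le p_5\}$.

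Otherwise write $x=(\bar p,y)$ and $\bar h=h(\bar p)$. Choose coordinates $(z,\theta)\in\C^{n-1}\times\R$ centred at $y$ in which $\alpha=d\theta+\frac12\sum(x_jdy_j-y_jdx_j)$ and $J_\xi$ is standard at $y$. By compactness, they have uniform size and uniform bounds. Define $J_x$ by \eqref{J}, with $J_\xi$ replaced by the lift to $\xi$ of the standard structure of $\C^{n-1}$. Then $d^c\Phi=k\la$ also holds for $J_x$, and $\tau_0$ is $J_x$-holomorphic. Put
\[ u=\bar h\int_{\bar p}^p\frac{dq}{h(q)^2},\qquad v=\sqrt{k\bar p}\;z,\qquad w=u-\frac{\bar h}{4\bar p}|v|^2+ik\bar h\theta . \]
Since $d^cu=k\bar h\alpha$, we get $d^c\Re w=d\Im w$. So $\zeta_x=(v,w)$ is a system of $J_x$-holomorphic coordinates.

The function $\mu=h/\bar h$ satisfies
\[ \frac{dp}{du}=\bar h\mu^2,\qquad \frac{d}{du}\Bigl(\frac1\mu\Bigr)=-h'(p), \]
and all derivatives of $h$ are $O(R^{-4})$. For $|u|\le5R$, it follows that $\mu-1$ and $p-\bar p$ are $O(R^{-3})$, and that the first two $u$-derivatives of $\mu$ are $O(R^{-4})$. For $|\zeta_x|<4R$ we have $|u|\le5R$ and $|z|,|\theta|\le4Rk^{-1/2}$. So the chart is defined on the whole ball and avoids $\{p\le1+a/2\}$.

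Next, $d\Phi/du=p/\bar h$ and $d^2\Phi/du^2=\mu^2$. Therefore
\[ \Phi=\Phi(x)+\frac{\bar p}{\bar h}\,u+\frac{u^2}2+O(1/R) \]
in the $\cC^4$ norm. Substituting $u=\Re w+\bar h|v|^2/4\bar p$ gives
\[ \Phi=\Phi(x)+\Re\Bigl(\frac{\bar p}{\bar h}\,w+\frac{w^2}4\Bigr)+\frac14\bigl(|v|^2+|w|^2\bigr)+O(1/R). \]
Removing the pluriharmonic terms yields $\varphi_x$ and proves (i). If $U_x$ meets $\{p\le p_4\}$, then $\bar h\ge cR^{-4}$, and (iii) follows.

Finally, $J-J_x$ vanishes on $\partial_p$ and $T$. On $\xi$ it is given, in the frame lifted from $\C^{n-1}$, by a smooth matrix function of $(z,\theta)$ vanishing at $0$. We have $z=v/\sqrt{k\bar p}$ and $\theta=\Im w/k\bar h$, and both scale factors are at most $k^{-1/2}$. The lifts of the coordinate fields of $v$ are $\cC^2$-bounded in the chart. This proves (ii).
\end{proof}

From now on $k$ is so large that the bound in (ii) is at most $e^{-R}$. In each chart, $g$ is then $O(1/R)$-close to the Euclidean metric in the $\cC^2$ norm. Covariant and coordinate derivatives of order at most $2$ thus give comparable norms. We write $B_x(r)=\{|\zeta_x|<r\}$.

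Let $\tau=\vartheta(p)\tau_0$, where $\vartheta$ is a fixed cutoff equal to $1$ for $p\le p_3$ and to $0$ for $p\ge p_4$. For $p\le p_4$, the function $h$ is a constant between $R^{-4}$ and $2R^{-4}$, and
\[ |\tau_0|=e^{-\pi(p^2-p_2^2)/h^2},\qquad |d\Phi|=p/h . \]
Together with (iii), this gives
\begin{equation}\label{tau}
\begin{aligned}
&|\nabla\tau|\ge e^{R} &&\text{for } p\le p_1,\\
&|\nabla^2\tau|\le CR^4|\nabla\tau| &&\text{in the charts, for } p\le p_3,\\
&\|\tau\|_{\cC^2}\le e^{-R} &&\text{for } p\ge p_3 .
\end{aligned}
\end{equation}

On $U_x$, choose a unit section of $E$ in which $\nabla$ reads $d-2\pi i\,d^c\varphi_x$, and multiply it by $e^{-2\pi\varphi_x}$. The result is a $J_x$-holomorphic frame $e_x$ with
\[ \nabla e_x=-4\pi\,\partial\varphi_x\,e_x,\qquad c\le|e_x|\,e^{\pi|\zeta_x|^2/2}\le C . \]
Let $\cN$ be a maximal $\frac12$-separated subset of $P'$. The balls $B_x(1)$, $x\in\cN$, cover $P'$. By a volume count in $U_x$, at most $D=CR^{2n}$ points of $\cN$ lie within distance $3R$ of any $x\in\cN$.

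Fix a cutoff $\rho$ equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Given complex affine functions $\ell_x$ on $\C^n$ with coefficients in the unit ball of $\C^{n+1}$, set
\[ t_x=\rho(|\zeta_x|/R)\,\ell_x(\zeta_x)\,e_x,\qquad t=\sum_{x\in\cN}t_x,\qquad s_0=\tau+t . \]
Each $t_x$ has $\cC^2$ norm at most $C$, so $\|t\|_{\cC^2}\le CR^{2n}$. Moreover $t_x$ is $J_x$-holomorphic on $B_x(R/2)$ and has $\cC^2$ norm at most $e^{-R}$ outside this ball. Combining this with (ii), (iii) and \eqref{tau}, we get for large $R$ and every choice of the $\ell_x$:
\begin{equation}\label{ah}
|\nabla''s_0|\le e^{-R/2}\ \text{ on } P,\qquad \|\nabla''_xs_0\|_{\cC^1(B_x(3))}\le e^{-R/2}\ \text{ for } x\in\cN .
\end{equation}
Here $\nabla''_x$ denotes the $J_x$-antilinear part.

We only ask that $\nabla s_0$ stay away from zero along a family of real hypersurfaces. Replacing transversality with such an avoidance condition goes back to Auroux \cite{Aur02}. We achieve it with the Lovász local lemma \cite[Corollary 5.1.2]{AS}: \emph{if finitely many events each have probability at most $q$, each is mutually independent of all but at most $\Delta$ others, and $e\,q(\Delta+1)\le1$, then with positive probability none of them occurs.}

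\begin{lem}\label{random}
There is $N=N(n)$ such that, for $\eta=R^{-N}$ and a suitable choice of the $\ell_x$, we have $|\nabla s_0|\ge\eta$ on
\[ G=\bigcup_{x\in\cN}\{1\le|\zeta_x|\le1+\eta^2\}\ \cup\ \Bigl(P\setminus\bigcup_{x\in\cN}B_x(1)\Bigr). \]
\end{lem}

\begin{proof}
Outside the unit balls we have $p<p_1$, so $|\nabla s_0|\ge e^R-CR^{2n}\ge1$.

At a point of $B_x(2)$ where $|\nabla s_0|\le1$, we have $|\nabla\tau|\le CR^{2n}$, and so $|\nabla^2s_0|\le CR^{2n+4}$ by \eqref{tau}. Hence $\min(|\nabla s_0|,1)$ is $\Lambda$-Lipschitz on $B_x(2)$, with $\Lambda=R^{2n+5}$.

Choose the $\ell_x$ independently and uniformly at random. Let $\mathcal A_x$ be the event that $|\nabla s_0|\le2\eta$ somewhere on the sphere $S_x=\{|\zeta_x|=1\}$. Fix $y\in S_x$ and condition on all the functions other than $\ell_x$. Changing $\ell_x$ by an affine function $\ell$ vanishing at $y$ changes $\nabla s_0(y)$ by $d\ell\otimes e_x(y)$. Such functions form a subspace of real dimension $2n$, on which this map has norm bounded below. By Fubini's theorem,
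\[ \operatorname{Prob}\bigl(|\nabla s_0(y)|\le3\eta\bigr)\le C\eta^{2n}. \]
The sphere has an $\eta/\Lambda$-dense subset with at most $C(\Lambda/\eta)^{2n-1}$ points, and $\mathcal A_x$ forces $|\nabla s_0|\le3\eta$ at one of them. Therefore
\[ \operatorname{Prob}(\mathcal A_x)\le C\Lambda^{2n-1}\eta . \]

Each event depends on at most $D$ of the random functions, and each function affects at most $D$ events. So we may take $\Delta=D^2$. With $N=(2n+5)(2n-1)+4n+1$ and $R$ large, the local lemma gives a choice for which $|\nabla s_0|>2\eta$ on every $S_x$. Since $\Lambda\eta^2\le\eta$, the Lipschitz bound concludes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{cap}]
On $B_x(3)$ write $s_0=Fe_x$. By \eqref{ah}, $\|\bar\partial F\|_{\cC^1}\le Ce^{-R/2}$. Hörmander's $L^2$ solution of the $\bar\partial$-equation on the ball and the interior elliptic estimate give a holomorphic function $F_x$ with $\|F-F_x\|_{\cC^1(B_x(2))}\le Ce^{-R/2}$.

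Add to $F_x$ a generic affine function, small enough to keep this bound, and put $s_x=F_xe_x$. By Sard's theorem, $s_x$ vanishes transversally and $-\log|s_x|$ is Morse on $B_x(2)$. Indeed, varying the affine function varies both the value of $F_x$ and, at fixed nonzero value, $\partial\log|s_x|$ submersively.

Order $\cN$. Let $b_x$ be a cutoff equal to $1$ on $B_x(1)$, supported in $B_x(1+\eta^2)$, with $|db_x|\le C\eta^{-2}$. Define
\[ s=s_0+\sum_{x\in\cN}\beta_x(s_x-s_0),\qquad \beta_x=b_x\prod_{y<x}(1-b_y). \]
Each point lies in at most $C$ of the balls $B_x(2)$, so
\[ \|s-s_0\|_{\cC^1}\le C\eta^{-2}e^{-R/2}. \]
We fix $R$ so large that this bound and $e^{-R/2}$ are both less than $\eta/100$.

On $G$, Lemma \ref{random} and \eqref{ah} give $|\nabla s|\ge\eta/2$ and $|\nabla''s|\le\eta/20$. So $s$ is quasiholomorphic and $\nabla s$ is onto there. In particular, the zeros of $s$ in $G$ are transverse and $-\log|s|$ has no critical point in $G$.

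Near a point outside $G$, every $b_x$ is identically $0$ or $1$, and at least one equals $1$. There $s=s_x$ for the first such $x$. This section is $J_x$-holomorphic, so $|\nabla''s|\le Ce^{-R}|\nabla s|$ by (ii). This proves (a).

For $p\le1+a/2$ we have $s=\tau_0$, which gives (b) and shows that $|s|$ decreases with $p$ there. Elsewhere, $|s|$ exceeds the value of $|\tau_0|$ at $p=1+a/2$ by at most $CR^{2n}$. The values of $|\tau_0|$ at $p=1$ and $p=1+a/2$ differ by at least $e^{cR^8}$, so (c) follows.

The numbers $R$ and $k_0$ depend only on bounds for the collar, for $J_\xi$, for the extension of $J$ and for the Darboux charts. These bounds can be taken uniform over a compact family of forms $\la$.
\end{proof}

\section{...As a source of exotic hyperplane sections}\label{exo}

To prove Theorem \ref{exotic}, we place in a Darboux ball a Liouville domain with homology above the middle dimension. We use the open case of Gromov's $h$-principle for isosymplectic embeddings.

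\begin{theo}[{\cite[\S3.4.2]{Gro86}, \cite[Theorem 12.1.1]{EM02}}]\label{gromov}
Let $(V,\omega_V)$ be an open symplectic manifold with $\dim V\le\dim X-2$, and $j:V\to X$ an embedding with $j^*[\omega]=[\omega_V]$. Suppose that $dj$ is homotopic, through injective bundle maps over $j$, to a map pulling $\omega$ back to $\omega_V$. Then $j$ is isotopic to an embedding $j_1$ with $j_1^*\omega=\omega_V$.
\end{theo}

\begin{lem}\label{domain}
For $n\ge3$, $\C^n$ contains a Liouville domain which is homotopy equivalent to a closed connected orientable manifold of dimension $n+1$.
\end{lem}

\begin{proof}
We start from the example of Geiges \cite{Gei95} and Mitsumatsu \cite{Mit95}. Let $S$ be the mapping torus of $A=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ acting on $T^2$. Since $\det(A-I)=-1$, we have $H^2(S;\Z)\cong H_1(S;\Z)\cong\Z$. In eigencoordinates $x,y$ and a suitable coordinate $t$ on the base, the forms $\alpha_1=e^tdx$ and $\alpha_2=e^{-t}dy$ descend to $S$. On $V=\R\times S$, with first coordinate $s$, put $\la_V=\sinh s\,\alpha_1+\cosh s\,\alpha_2$. Then
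\[ d\la_V=(\cosh s\,ds+\sinh s\,dt)\wedge\alpha_1+(\sinh s\,ds-\cosh s\,dt)\wedge\alpha_2 . \]
The four $1$-forms appearing here make up a coframe. So $d\la_V$ is symplectic and $TV$ is symplectically trivial. The Liouville field satisfies $Z\cdot s=\tanh2s$.

By Hirsch \cite{Hir61}, the closed orientable $3$-manifold $S$ embeds in $\R^5$. The normal bundle has rank $2$ and zero Euler class, so it is trivial. We obtain an embedding $j:V\to\C^3$ with a normal framing. In a symplectic trivialisation of $TV\oplus\C$, the differential $dj$ and this framing define a map $V\to GL_6^+(\R)\simeq SO(6)$.

Project this map to $SO(6)/U(3)\cong\CP^3$. As $V$ has the homotopy type of a $3$-manifold, the homotopy class of the projection is determined by the pullback of the generator of $H^2(\CP^3;\Z)$. This pullback is torsion because $H^2(SO(6);\Z)=\Z/2$, hence zero because $H^2(V;\Z)\cong\Z$. So our map is homotopic into $U(3)$, and Theorem \ref{gromov} gives a symplectic embedding $(V,d\la_V)\to\C^3$.

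Its normal bundle has $c_1=0$, so it is trivial. By the symplectic neighbourhood theorem, $\{|s|\le1\}\times D^{n-2}$ embeds symplectically in $\C^n$ for a small disc $D\subset\C$. The disc contains an annulus symplectomorphic to a neighbourhood of the zero section in $T^*S^1$. For small $\epsilon$ we therefore get a symplectic embedding of
\[ W_0=\{s^2+|\nu|^2/\epsilon^2\le1\}\subset V\times T^*T^{n-2}, \]
where $\nu$ is the fibre coordinate. The sum of $\la_V$ and the canonical form makes $W_0$ a Liouville domain, and $W_0$ retracts onto $S\times T^{n-2}$.
\end{proof}

The Liouville form of $W_0$ does not extend as a primitive to $\C^n$. This is harmless, since we only need the Bohr--Sommerfeld condition.

\begin{proof}[Proof of Theorem \ref{exotic}]
Let $W$ consist of $r$ disjoint rescaled copies of $W_0$ in a Darboux ball. Condition (i) of Corollary \ref{convex} holds for every $k$. So, for all large $k$, we obtain $Y$ and $f$ as in Theorem \ref{main}.

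A nondegenerate critical point of a function with a Liouville pseudogradient has index at most $n$ \cite[Chapter 11]{CE12}. Thus $H_j(X\setminus Y,W)=0$ for $j>n$, and $H_j(X\setminus Y)\cong H_j(W)$ for these $j$. The latter group is $\Z^r$ for $j=n+1$ and vanishes for $j>n+1$.

By duality, $H^{n-1}(X,Y)\cong\Z^r$ and $H^i(X,Y)=0$ for $i\le n-2$. As $n\ge3$, this shows that $Y$ is connected. If $X=\CP^n$, restriction to the symplectic submanifold $Y$ is injective on real cohomology in degrees at most $2n-2$. We get an exact sequence
\[ 0\to H^{n-2}(\CP^n;\R)\to H^{n-2}(Y;\R)\to\R^r\to0 .\qedhere \]
\end{proof}

\section{...As minima in affine complements of optimal degree}\label{kah}

In this section $X$ is Kähler, distances refer to the Kähler metric, and constants depend only on $(X,\omega)$. We need the usual peak sections (compare \cite[Proposition 34]{Don96}), with estimates that do not depend on the bundle.

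\begin{lem}\label{peak}
For $k$ large, every bundle $E$ of level $k$ and every unit vector $v\in E_y$, there is a holomorphic section $s_v$ such that, with $\ell=\operatorname{dist}(x,y)$:
\[ |s_v(x)|\le e^{-k\ell^2}+e^{-ck},\qquad |s_v(x)-e^{-\pi k\ell^2/2}\,\Pi v|\le C_Rk^{-1/2}\ \text{ if }\ \ell\sqrt k\le R . \]
Here $\Pi$ is parallel transport along the geodesic from $y$ to $x$.
\end{lem}

\begin{proof}
On a ball of fixed radius $3r_0$ about $y$, choose a potential $\varphi=\ell^2/4+O(\ell^3)$ of $\omega$. There is a holomorphic frame $e$ with $e(y)=v$ and $\nabla e=-4\pi k\,\partial\varphi\,e$. For small $r_0$ we have $|e|\le e^{-k\ell^2}$. Since $d^c(\ell^2)$ vanishes on radial vectors, $e=\exp(-\pi k\ell^2/2+O(k\ell^3))\,\Pi v$.

Let $\chi$ be a cutoff on this ball equal to $1$ for $\ell\le2r_0$. Then $\nabla''(\chi e)$ is exponentially small in $k$. Hörmander's estimate \cite[Theorem VIII.6.5]{Dem12}, whose constant involves only the curvature, gives $u$ with exponentially small $L^2$ norm such that $s_v=\chi e-u$ is holomorphic. Now apply the mean value inequality on balls of radius $k^{-1/2}$: to $u$ where $\ell\le r_0$, and to $s_v$ elsewhere.
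\end{proof}

\begin{prop}\label{effective}
There is $C$ with the following property. Let $Q$ be isotropic with reach at least $\varrho\in(0,1]$, and let $k\ge C\varrho^{-2}$. Suppose that some bundle $E$ of level $k$ has a unit section $\sigma$ over $Q$ with $|\nabla\sigma|\le\sqrt k/C$. Then $k$ is a good degree for $Q$.
\end{prop}

\begin{proof}
Let $\delta$ be the distance to $Q$. The second fundamental form of $Q$ is $O(1/\varrho)$, so Jacobi field estimates give the following on a tube $\{\delta<c\varrho\}$. The nearest point projection is $2$-Lipschitz. The Hessian of $\delta^2/2$ is within $O(\delta/\varrho)$ of the orthogonal projection onto the parallel translate of the normal space. In particular $\operatorname{Hess}\delta\ge-O(1/\varrho)$ off $Q$. Since $TQ\perp iTQ$, the function $\delta^2$ is $\C$-convex on the tube if $c$ is small.

Let $x,y\in Q$ be at distance $\ell<c\varrho$. The geodesic between them stays within $O(\ell^2/\varrho)$ of $Q$, by the bound on $\operatorname{Hess}\delta$. Together with its projection to $Q$, it bounds a surface of area $O(\ell^3/\varrho)$. The angle between $\Pi\sigma(y)$ and $\sigma(x)$ is therefore at most
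\begin{equation}\label{angle}
O(k\ell^3/\varrho)+2\ell\sup|\nabla\sigma| .
\end{equation}

As in \cite{AGM01}, take a maximal $k^{-1/2}$-separated set $\cN\subset Q$ and put $s=\sum_{y\in\cN}s_{\sigma(y)}$. A ball of radius $jk^{-1/2}$ contains $O(j^{2n})$ points of $\cN$ for $j\ge1$. By Lemma \ref{peak}, we can fix $R\ge1$, independent of $Q$ and of large $k$, such that at any $x\in X$ the terms with $\operatorname{dist}(x,y)>Rk^{-1/2}$ have total norm less than $0.01$.

Now choose $C$ so large that the following three conditions hold:
\begin{itemize}
\item $2Rk^{-1/2}<c\varrho$;
\item \eqref{angle} is at most $1$ for $\ell\le Rk^{-1/2}$;
\item at any point, the errors $C_Rk^{-1/2}$ of the remaining terms add up to less than $0.01$.
\end{itemize}
At $x\in Q$, the main parts of these remaining terms have positive real part relative to $\sigma(x)$, and one of them has $\ell\le k^{-1/2}$. Hence $|s(x)|\ge e^{-\pi/2}\cos1-0.02>0.08$. Multiplying $s$ by $25$, we get
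\[ |s|>2\ \text{ on } Q,\qquad |s|<\tfrac12\ \text{ on }\{\delta>Rk^{-1/2}\}. \]
The peak sections have no common zero, so by Bertini's theorem we may also assume that $s$ vanishes transversally. Let $Y=s^{-1}(0)$.

The function $f_1=-\log|s|$ is $\C$-convex and exhausting on $X\setminus Y$. Choose $\epsilon>0$ with $\epsilon\delta^2<0.1$ on the tube $\{\delta<2Rk^{-1/2}\}$. On this tube, let $f$ be a regularised maximum of $\epsilon\delta^2$ and $f_1$ which equals their maximum where they differ by at least $0.1$. Outside the tube, let $f=f_1$. Then $f$ is smooth, $\C$-convex and exhausting. It is positive off $Q$ and equals $\epsilon\delta^2$ near $Q$. Its other critical points lie in a compact subset of $X\setminus(Y\cup Q)$, and a $\cC^2$-small perturbation makes them nondegenerate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{kahler} (a) and (c)]
For (a), Lemma \ref{bundle} provides $\sigma$ with $\nabla\sigma=0$ along $Q$. For (c), the Poincaré dual of $Y$ shows that the condition is necessary. Conversely, Lemmas \ref{adjust} and \ref{bundle} provide $\sigma$ with $|\nabla\sigma|$ bounded along $Q$ independently of $k$. In both cases Proposition \ref{effective} applies.
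\end{proof}

\begin{rem}
Part (c) is consistent with Lemma \ref{necessary}, because $dd^cf$ is not proportional to $\omega$ near $Q$.
\end{rem}

The lower bound rests on a local obstruction, modelled on the Lagrangian disc of Duval and Sibony \cite{DS95} which is not polynomially convex.

\begin{lem}\label{hull}
For $n\ge2$, there are a compactly supported Hamiltonian diffeomorphism $\Psi$ of $\C^n$ and a compact set $H\subset\C^n$ such that no $\C$-convex function defined near $H$ attains its minimum over $H$ at every point of $H\cap\Psi(\R^n)$.
\end{lem}

\begin{proof}
Let $D_\pm\subset\C$ be the closed unit discs centred at $\pm\frac12$. Let $I_\pm\subset\partial D_\pm$ be short closed arcs around $\mp\frac12$, so that $I_\pm\subset\operatorname{Int}D_\mp$. Let $A_\pm$ be the closure of $\partial D_\pm\setminus I_\pm$. In $\C^2=\C^2\times\{0\}\subset\C^n$, put
\begin{align*}
H&=(D_+\times I_+)\cup(I_+\times D_-)\cup(D_-\times I_-)\cup(I_-\times D_+),\\
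K&=(A_+\times I_+)\cup(I_+\times A_-)\cup(A_-\times I_-)\cup(I_-\times A_+).
\end{align*}
Each of the four pieces of $H$ is a union of holomorphic discs. Their boundary points lie either in $K$ or in the interior of a disc of the next piece, in cyclic order. So every point of $H\setminus K$ is interior to a holomorphic disc contained in $H$. A $\C$-convex function can therefore attain its maximum over $H$ only on $K$. If it were minimal on all of $K$, it would be constant on $H$, which is impossible.

The set $K\times[-1,1]^{n-2}$ consists of four disjoint Lagrangian cubes. Shrink each cube within itself, flatten it onto a tangent plane, and move it into $\R^n$ by unitary motions, keeping the cubes disjoint. Cubes being contractible, this Lagrangian isotopy extends to a compactly supported Hamiltonian isotopy. Take for $\Psi$ the inverse of its final map, so that $K\subset\Psi(\R^n)$.
\end{proof}

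\begin{proof}[Proof of Theorem \ref{kahler} (b)]
Let $\gamma_m\subset\C/\Z[i]$ be the closed geodesic through $0$ with direction $m+i$. It is the image of $\R/\Z$ under an element of $SL_2(\Z)$. The Lagrangian torus $\gamma_m^n$ is Bohr--Sommerfeld at level $1$, because its first homology injects into that of $X$.

Take $m^2$ equally spaced points on $\gamma_m$, and hence $m^{2n}$ points on $\gamma_m^n$. The balls of radius $1/5m$ about these points are disjoint, and each meets $\gamma_m^n$ in a flat disc. In each ball, apply a copy of $\Psi$, rescaled so that its support and the copy of $H$ lie in the concentric ball of radius $1/10m$. Let $Q_m$ be the resulting torus. It is the image of $(\R/\Z)^n$ under a symplectomorphism. After dilation by $m$, it consists of parallel planes at distance at least $\frac12$ from one another, modified in disjoint balls by one fixed model. So its reach is at least $c/m$.

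Let $k$ be a good degree for $Q_m$, with hyperplane section $Y$. By Lemma \ref{hull}, $Y$ meets every copy of $H$. By Lelong's inequality, it then has volume at least $c\,m^{2-2n}$ in each of the $m^{2n}$ balls. The total volume of $Y$ is
\[ \frac1{(n-1)!}\int_Y\omega^{n-1}=nk , \]
so $k\ge c\,m^2/n$.
\end{proof}

\end{document}
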